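# Root-n inference for the average treatment effect when p > n: dense models and an unknown covariate distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the number of confounders $p$ is proportional to the sample size $n$ and nothing is sparse, neither the outcome regression nor the propensity score can be estimated consistently. For $p>n$, available root-$n$ inference for the average treatment effect (ATE) relies on Gaussian covariates with known covariance, or on universality conditions that reduce to this case. We remove these requirements. Our covariates follow an unknown sub-Gaussian law and are weakly dependent along a known ordering. Both nuisance functions are generalized linear models with arbitrary coefficient vectors of bounded norm. For every bounded ratio $p/n$, we construct a root-$n$ consistent, asymptotically normal estimator with uniformly valid confidence intervals. For $p\le n^{4/3-\delta}$, its error is of order $n^{-1/2}+\sqrt p/n$, which is minimax optimal in the linear-logistic model. The estimator is an unbiased estimate of a polynomial generated by Newton's method. The main technical result shows that sampling noise passes almost linearly through this iteration, even though the noise has non-vanishing norm.

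## 1. Introduction

Observational studies often adjust for a very large number of covariates, each of which may matter a little. Standard guarantees for double machine learning [1] require consistent nuisance estimates, and these do not exist in such problems.

We observe $n$ i.i.d. copies of an outcome $y$, a binary treatment $A$ and covariates $x$. Under unconfoundedness, consistency and positivity, the ATE is
$$\Delta=\mathbb E\big[\mathbb E(y\mid A=1,x)-\mathbb E(y\mid A=0,x)\big].$$
Jiang, Mukherjee, Sen and Sur [2] proved a central limit theorem (CLT) for the cross-fit augmented inverse probability weighted estimator when $p/n$ has a positive limit and the coefficients are dense. They assume i.i.d. Gaussian covariates and a linear outcome model. Their least squares step requires $p/n<1/6$. They ask for confidence intervals, for more general covariates, and for a theory of optimality.

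Later work reached $p>n$ by exploiting Gaussian covariates with an accessible covariance matrix [3, 4]. Some structure is needed here. With an unrestricted unknown covariance and $p/n\to\kappa>1$, even one linear regression coefficient cannot be estimated at the root-$n$ rate [5]. This leaves the following question. Is root-$n$ inference possible for $p>n$ under a qualitative assumption on the covariates, with their distribution neither Gaussian nor known?

We show that weak dependence suffices. This is a natural assumption for covariates ordered along a genome or in time.

### 1.1 Our contributions

1. For every bounded $p/n$, we prove a CLT for an ATE estimator and give a consistent variance estimator (Theorem 3.1). The covariates may be discrete, skewed and nonstationary, with unknown mean and covariance. Their range of dependence may be almost $\sqrt n$.
2. Both nuisance models may be nonlinear. The coefficients need only have bounded norm, so sparse, dense and mixed vectors are all covered.
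3. For $p\le n^{4/3-\delta}$, the estimator attains the rate $n^{-1/2}+\sqrt p/n$. In the linear-logistic model, this rate cannot be improved even when the covariates are known to be standard Gaussian (Theorem 3.2).
4. We develop a method for analyzing nonlinear estimating equations in this regime that uses no Gaussian identity for the covariates.

Both models must be correctly specified, and the estimator is not known to be computable in polynomial time. Section 5 discusses these limitations.

**Organization.** Section 2 gives the setting, the estimator and related work. Section 3 states the results, Section 4 outlines the proof, and Section 5 lists open questions. Complete proofs are in the appendices.

### 1.2 Notation

We write $\|\cdot\|$ for Euclidean and Frobenius norms, $\|\cdot\|_{\rm op}$ for operator norms and $\|\cdot\|_q$ for $L^q$ norms. Matrices of size $(p+1)\times3$ are treated as vectors. We set $(N)_r=N(N-1)\cdots(N-r+1)$ and
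$$\bar p=\max(p,n),\qquad r_n=\sqrt{\bar p}/n,\qquad L=\log n,\qquad N=\lfloor n/3\rfloor.$$

## 2. Setup

Let $x=(1,x_1,\dots,x_p)^\top$, and suppose that
$$\mathbb P(A=1\mid x)=\sigma(x^\top\beta),\qquad \mathbb E(y\mid A=a,x)=g(x^\top\beta^{(a)}).\tag{2.1}$$
Fix $K\ge1$, $\delta\in(0,1/10)$ and a continuous function $v_0:\mathbb R\to(0,1/2]$. The links $\sigma:\mathbb R\to(0,1)$ and $g:\mathbb R\to\mathbb R$ are known, have positive derivatives, and satisfy
$$|\sigma^{(r)}(t)|+|g^{(r)}(t)|\le K^{r+1}r!\,e^{K|t|}\qquad(r\ge0).$$
For large $K$, this covers the logistic, probit and complementary log-log links, and also $g(t)=t$ and $g(t)=e^t$.

We assume throughout that $p\le n^{4/3-\delta}$. Let $\mathcal P_n$ be the class of laws satisfying (2.1) and the following conditions.

* **(A1)** The vectors $\beta,\beta^{(0)},\beta^{(1)}$ have norm at most $K$.
* **(A2)** $\|u^\top x\|_q\le K\sqrt q\,\|u\|$ for all $u$ and $q\ge1$. Also $\operatorname{Cov}(x_1,\dots,x_p)\succeq K^{-1}I$.
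* **(A3)** Let $\ell=\lfloor n^{1-2\delta}/\sqrt{\bar p}\rfloor$. For every $j$, the joint law of $(x_i)_{i\le j}$ and $(x_i)_{i>j+\ell}$ is within total variation $n^{-6}$ of the product of its two marginals.
* **(A4)** The error $\epsilon=y-g(x^\top\beta^{(A)})$ satisfies $\mathbb E(\epsilon^2\mid A,x)\ge v_0(x^\top\beta^{(A)})$ and $\mathbb E(\epsilon^4\mid A,x)\le K\exp(K|x^\top\beta^{(A)}|)$.

Condition (A3) is absolute regularity, or $\beta$-mixing, at a single lag. It holds for $\ell$-dependent sequences and, for large $n$, for geometrically $\beta$-mixing sequences. The model of [2] is a special case after rescaling the covariates by $\sqrt n$.

The estimator starts from moment equations. Put $\bar\Theta=(\beta,\beta^{(1)},\beta^{(0)})$. For a small constant $\omega>0$, define
$$V=x\,\big(A,\ \omega Ay,\ \omega(1-A)y\big),\qquad f(t)=g(t_2)-g(t_3),$$
$$h(t)=\big(\sigma(t_1),\ \omega\sigma(t_1)g(t_2),\ \omega(1-\sigma(t_1))g(t_3)\big)^\top .$$
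With $M(\Theta)=\mathbb E[x\,h(\Theta^\top x)^\top]$ and $F(\Theta)=\mathbb Ef(\Theta^\top x)$, we have
$$\mathbb EV=M(\bar\Theta),\qquad\Delta=F(\bar\Theta).$$
Both $M$ and $F$ depend on the unknown covariate law. The constants $\omega,\varsigma,C_0,\eta,T_0$ in the construction depend only on $K$ and the links, and are fixed in Appendix D.

**(i) Blocks.** Let $b=\lceil n^{2-\delta}/\bar p\rceil$. Draw an offset $j_0$ uniformly from $\{1,\dots,b\}$, independently of the data. Cut the covariate sequence after coordinates $j_0,j_0+b,j_0+2b,\dots$. This gives $G$ blocks. The constant coordinate joins the first block.

**(ii) Polynomial links.** Let $D=2\lceil C_0L^2\rceil$. Expand $\sigma$ and $g$ in the Hermite basis of $N(0,\varsigma^2)$ and truncate at degree $D/2$. Substituting the truncations in $h$ and $f$ gives polynomials $h_D,f_D$ of degree at most $D$.

**(iii) Features.** Split the sample into three folds. For $i\le N$, let $Z_i$ contain $V_i$ and all within-block monomials $x_B^\nu$ with $1\le|\nu|\le D+1$. The monomials are evaluated on observation $N+i$ for odd blocks and on observation $2N+i$ for even blocks.

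A generic point of the feature space is $z=(m,(z_{B,\nu}))$. It defines a linear functional $E_z$ on polynomials of degree at most $D+1$ by $E_zx^\nu=\prod_Bz_{B,\nu_B}$, where $z_{B,0}=1$. Set
$$R_z(\Theta)=E_z[x\,h_D(\Theta^\top x)^\top]-m,\qquad F_z(\Theta)=E_zf_D(\Theta^\top x).$$

**(iv) Newton's method.** Let $J=\lceil L^8\rceil$ and $T=T_0+\lceil\log_2J\rceil$. Put $J_t=1$ for $t<T_0$, and $J_t=J$ otherwise. Start from $\Theta_0=0$. At step $t$, start from $W_0=0$ and compute
$$W_{j+1}=W_j-\eta\{R_z(\Theta_t)+\nabla R_z(\Theta_t)[W_j]\},\qquad\Theta_{t+1}=\Theta_t+W_{J_t}.\tag{2.2}$$
Then $\Psi(z)=F_z(\Theta_T)$ is a polynomial in $z$. Its degree is $n^{o(1)}$.

**(v) Unbiased estimation.** A polynomial $\Phi$ of degree at most $N$ has a unique *polar form* $\Phi^\flat(z_1,\dots,z_N)$. This is the symmetric function that is affine in each argument and satisfies $\Phi^\flat(z,\dots,z)=\Phi(z)$. At i.i.d. arguments, it is the U-statistic for $\Phi(\mathbb EZ)$. Define
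$$\hat\Delta=\Psi^\flat(Z_1,\dots,Z_N),\qquad \hat v=\hat\Delta^2-(\Psi^2)^\flat(Z_1,\dots,Z_N).$$

### 2.1 Background

**Treatment effects in the proportional regime.** For sufficiently small $p/n$, estimators based on least squares are root-$n$ consistent under a linear outcome model [2, 6]. Celentano and Wainwright [3] obtain consistency for $p>n$. They assume Gaussian covariates whose covariance is known or estimable in operator norm.

The closest work is by Chen, Liu and Mukherjee [4], who also start from moments such as $\mathbb E[xA]$ and $\mathbb E[xAy]$. They prove root-$n$ normality at every aspect ratio for Gaussian covariates with known covariance. Their universality results require independent coordinates after whitening, and delocalized coefficients. Their root-$n$ result for unknown covariance requires Gaussian covariates and $p$ below a constant multiple of $n$, with an invertible sample covariance. See [7] for a survey of open problems.

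**Unknown covariance.** Limits on estimating linear model functionals with unknown covariance appear in [5, 8, 9]. Block-diagonal covariance has been used for heritability estimation [10].

**Higher-order bias correction.** Unbiased estimation of an approximating polynomial is classical [11, 12]. It is related to higher-order influence functions [13], higher-order orthogonality [14] and Taylor-based estimators of smooth functionals [15, 16].

**Key distinctions in our setting.** Gaussian methods use Stein's lemma to reduce the problem to a few inner products among the coefficient vectors. Under (A1)–(A3), the law of $x^\top\beta$ is not determined by such inner products, and it can be far from normal. Nor is there a consistent pilot estimator around which to expand. Even for linear $g$, the matrix $\mathbb E[Axx^\top]$ depends on the unlearnable vector $\beta$ and need not be banded.

## 3. Main Results

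Our first result gives inference at every aspect ratio.

**Theorem 3.1.** *Fix $\kappa<\infty$ and suppose that $p\le\kappa n$. There are numbers $s_n^2$, depending on the law and the offset and bounded away from $0$ and $\infty$, such that uniformly over $\mathcal P_n$,*
$$\frac{\sqrt N(\hat\Delta-\Delta)}{s_n}\overset d\to N(0,1),\qquad\frac{N\hat v}{s_n^2}\overset p\to1 .$$
*Consequently, $\hat\Delta\pm z_{1-\alpha/2}\sqrt{\max(\hat v,0)}$ has asymptotic coverage $1-\alpha$ uniformly over $\mathcal P_n$, and length $O_p(n^{-1/2})$.*

The variance is given in (A.5). It is the sum of an influence-function variance and a second-order term of size $O(\bar p/n)$. The second term is the analogue of the variance inflation found in [2].

The next result determines the optimal rate, including when $p/n$ diverges.

**Theorem 3.2.** *Suppose that $p\le n^{4/3-\delta}$.*

*(i) For every $t>0$, $\ \sup_{\mathcal P_n}\mathbb P(|\hat\Delta-\Delta|>t\,r_n)\le C/t^2+o(1)$.*

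*(ii) Let $\sigma$ be logistic, $g$ the identity and $K$ sufficiently large. There is $c>0$ such that, for large $n$, every estimator $\tilde\Delta$ satisfies*
$$\sup_{\mathcal P_n}\mathbb P(|\tilde\Delta-\Delta|\ge c\,r_n)\ge1/4.$$
*This holds already with i.i.d. standard Gaussian covariates and Gaussian errors.*

Within this range, root-$n$ estimation in the linear-logistic model is therefore possible exactly when $p=O(n)$. Replacing known Gaussian covariates by an unknown weakly dependent law costs only a constant factor.

**Remark 1.** Condition (A3) can be replaced by a known partition into independent groups of size at most $b$, with arbitrary dependence inside each group. Merge the groups into at most $p/b+2$ blocks of size at most $2b$. The proofs then apply with no cutting error. For $p=O(n)$, this allows groups of size $n^{1-\delta'}$ for any $\delta'>\delta$.

## 4. Proof Outline

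**Random cuts.** We replace the covariate law by the product of its block marginals. This changes $M$ by the norm of the coefficients near the cuts, which is about $\sqrt{\ell/b}$ and can greatly exceed $n^{-1/2}$. However, the effect on the ATE is *quadratic* in that norm. The random offset makes it $O_p(\ell/b)=o_p(r_n)$ for every coefficient vector. Blocking and randomly shifted partitions are standard devices.

**A shallow polynomial.** Newton's method solves the moment equations to superpolynomial accuracy in $O(\log\log n)$ steps. Hence any polylogarithmic loss per step accumulates only to $n^{o(1)}$.

**Noise propagation.** As a proof device, we run (2.2) with an independent estimate in every input slot, so that every iterate is unbiased. When $p\ge n$, these estimates have errors of non-vanishing norm.

What matters, however, is the *Frobenius norm of the error covariance* $S$. The errors enter through averages over $x$, and the variance of such an average involves $x^\top Sx'$ for two nearly independent draws $x,x'$. This quantity has size about $\|S\|\approx\sqrt{\bar p}/n$, which is small. Lemma C.1 shows that nonlinear terms contribute only $O(\sqrt b\,\|S\|^2)$ to the Frobenius norm of the next covariance, up to logarithmic factors. The recursion is therefore essentially linear.

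**Removing the losses.** We apply this analysis with a sample size polynomially smaller than $n$. It bounds all Hoeffding components of $\hat\Delta$ at once. Components of order $r$ have variance proportional to the $r$th power of the inverse sample size. At the full sample size, all orders $r\ge3$ are then negligible. The remaining linear and quadratic terms satisfy a martingale CLT.

## 5. Discussions and Open Questions

(i) **Computation.** The statistic $\hat\Delta$ has order $n^{o(1)}$, and we do not know how to compute it efficiently. The split estimator of Appendix C can be computed in time $n^{O(\log n)}$, by dynamic programming over blocks and subsets of its $O(D)$ linear forms. With batches of size $n^{1-o(1)}$, it attains the rate $n^{o(1)}r_n$. A practical version remains open.

(ii) **Efficiency.** We obtain the optimal rate, but make no claim about the optimal variance.

(iii) **Misspecification.** The proof uses both models in (2.1). We do not establish double robustness.

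(iv) **Other dependence structures.** It would be useful to cover spatial fields, unknown orderings and latent factors. The result in [5] indicates that dependence cannot be left unrestricted.

(v) **Larger dimension.** The restriction $p\le n^{4/3-\delta}$ comes from the proof. We do not know whether the rate persists up to $p=o(n^2)$.

## References

[1] V. Chernozhukov et al. Double/debiased machine learning for treatment and structural parameters. *Econom. J.* (2018).

[2] K. Jiang, R. Mukherjee, S. Sen and P. Sur. A new central limit theorem for the augmented IPW estimator: variance inflation, cross-fit covariance and beyond. arXiv:2205.10198.

[3] M. Celentano and M. Wainwright. Challenges of the inconsistency regime: novel debiasing methods for missing data models. arXiv:2309.01362.

[4] X. Chen, L. Liu and R. Mukherjee. Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

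[5] J. Lu. Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

[6] S. Yadlowsky. Explaining practical differences between treatment effect estimators with high dimensional asymptotics. Preprint (2022).

[7] A. Maleki et al. High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.

[8] N. Verzelen and E. Gassiat. Adaptive estimation of high-dimensional signal-to-noise ratios. *Bernoulli* (2018).

[9] W. Kong and G. Valiant. Estimating learnability in the sublinear data regime. *NeurIPS* (2018).

[10] Y. Song, X. Lin and P. Sur. HEDE: heritability estimation in high dimensions by ensembling debiased estimators. arXiv:2406.11184.

[11] W. Hoeffding. A class of statistics with asymptotically normal distribution. *Ann. Math. Statist.* (1948).

[12] O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* (1999).

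[13] J. Robins, L. Li, E. Tchetgen Tchetgen and A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* (2008).

[14] S. Bonhomme, K. Jochmans, W. Newey and M. Weidner. Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.

[15] V. Koltchinskii and M. Li. Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.

[16] W. Chang and A. Kuchibhotla. Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

[17] P. Hall and C. Heyde. *Martingale Limit Theory and Its Application* (1980).

## Appendix A. Proofs of Theorems 3.1 and 3.2

### A.1 Notation and a representation

Throughout, $n$ is large. Constants $C,c$ depend only on $K,\delta,v_0$ and the links, and also on $\kappa$ in Section A.3. All bounds are uniform over $\mathcal P_n$. Our choices give
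$$\sqrt{\bar p}\le b\le2n^{1-\delta},\qquad b\bar p\le2n^{2-\delta},\qquad G\le3\sqrt{\bar p},\qquad\ell/b\le n^{-\delta}r_n.\tag{A.1}$$

Let $P^\otimes$ be the product of the block marginals of $x$, with expectation $\mathbb E^\otimes$. Any product of marginals of $x$ satisfies (A2) with $CK$ in place of $K$. Indeed, the mean is unchanged, and squared sub-Gaussian norms of independent centered summands add, up to a constant.

Iterating (A3) shows that $k$ intervals of coordinates, separated by at least $\ell$ indices, are within total variation $kn^{-6}$ of independent. Thus $(Z_i)_{i\le N}$ is within total variation $n^{-4}$ of an i.i.d. sample with the same mean $z_0$, in which $V$ and the feature vectors of all blocks are mutually independent. It suffices to prove the results for this sample, and we use it from now on. Note that $E_{z_0}=\mathbb E^\otimes$. Write $\xi_i=Z_i-z_0$.

The polar form in $N'$ arguments has the expansion
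$$\Phi^\flat(z_0+\xi_1,\dots,z_0+\xi_{N'})=\sum_{I\subset\{1,\dots,N'\}}\frac{\nabla^{|I|}\Phi(z_0)[(\xi_i)_{i\in I}]}{(N')_{|I|}},\tag{A.2}$$
and its terms are uncorrelated. By uniqueness, $(\Phi\Phi')^\flat$ is the average of $\Phi^\flat(Z_{\mathcal J})\Phi'^\flat(Z_{\mathcal J^c})$ over sets $\mathcal J$ of size $\lfloor N/2\rfloor$. Hence
$$\mathbb E|(\Phi\Phi')^\flat|\le\|\Phi^\flat(Z_{\mathcal J})\|_2\,\|\Phi'^\flat(Z_{\mathcal J^c})\|_2.\tag{A.3}$$

**Lemma A.1.** *The degree of $\Psi$ is $n^{o(1)}$. There is an event $\mathcal E$, determined by the offset, with $\mathbb P(\mathcal E^c)\le Cn^{-\delta/2}$, on which the following holds. There are a linear map $\xi\mapsto\zeta(\xi)$, into a space of dimension at most $7\bar p$, and a symmetric matrix $Q$. Write $a(\xi)$ for the first coordinate of $\zeta(\xi)$, and $k(\xi,\xi')=\zeta(\xi)^\top Q\zeta(\xi')$. Then:*

*(a) $\|Q\|_{\rm op}\le C$, $\ \mathbb E\langle u,\zeta(\xi_1)\rangle^4\le C\|u\|^4$ for all $u$, and $\mathbb Ea(\xi_1)^2\ge c$.*

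*(b) $|\Psi(z_0)-\Delta|\le Cn^{-\delta/2}r_n$.*

*(c) $\Psi(z_0+\xi)=\Psi(z_0)+\Psi_1(\xi)+\Psi_2(\xi)$, where $\Psi_1(\xi)=a(\xi)+\tfrac12k(\xi,\xi)$. For $N/3\le N'\le N$,*
$$\mathbb E\,\Psi_2^\flat(\xi_1,\dots,\xi_{N'})^2\le n^{-\delta/5}r_n^2.$$

We prove the lemma in Appendix B. From here on, condition on an offset in $\mathcal E$. Put $\zeta_i=\zeta(\xi_i)$, $a_i=a(\xi_i)$, $k_{ij}=k(\xi_i,\xi_j)$ and $\Sigma_\zeta=\operatorname{Cov}(\zeta_1)$. Part (a) gives
$$\|\Sigma_\zeta\|_{\rm op}\le C,\qquad\mathbb E\|\zeta_1\|^4\le C\bar p^2,\qquad\mathbb Ek_{12}^2\le C\bar p,\qquad\mathbb Ek_{12}^4\le C\bar p^2.\tag{A.4}$$
Moreover,
$$\Psi_1^\flat=\frac1N\sum_ia_i+\frac1{(N)_2}\sum_{i<j}k_{ij},\qquad s_n^2:=N\,\mathbb E(\Psi_1^\flat)^2=\mathbb Ea_1^2+\frac{\mathbb Ek_{12}^2}{2(N-1)}.\tag{A.5}$$
For offsets outside $\mathcal E$, set $s_n=1$.

### A.2 Proof of Theorem 3.2(i)

By (A.4) and (A.5), $\mathbb E(\Psi_1^\flat)^2\le Cr_n^2$. Parts (b) and (c) of Lemma A.1 and Chebyshev's inequality complete the proof. ∎

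### A.3 Proof of Theorem 3.1

Now $\bar p\le CN$, so $c\le s_n^2\le C$. Lemma A.1 gives $\hat\Delta-\Delta=\Psi_1^\flat+o_p(N^{-1/2})$.

**Normality.** With $e_1$ the first basis vector, write
$$\sqrt N\Psi_1^\flat=N^{-1/2}\sum_i\langle\zeta_i,\vartheta_i\rangle,\qquad\vartheta_i=e_1+\frac1{N-1}Q\sum_{j<i}\zeta_j .$$
The summands are martingale differences. Each coordinate of $\sum_{j<i}\zeta_j$ has $L^4$ norm $O(\sqrt N)$, so $\mathbb E\|\vartheta_i\|^4\le C$. The fourth moments of the martingale differences therefore sum to $O(1/N)$.

The sum of conditional variances is $N^{-1}\sum_i\vartheta_i^\top\Sigma_\zeta\vartheta_i$, with mean $s_n^2$. Expand $\vartheta_i^\top\Sigma_\zeta\vartheta_i$ in the $\zeta_j$. Its linear, off-diagonal and diagonal parts have variances $O(1/N)$, $O(\bar p/N^2)$ and $O(\bar p^2/N^3)$. All tend to zero. The martingale CLT under the Lyapunov and conditional variance conditions [17, Corollary 3.1] gives the first claim.

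**Variance estimation.** The quadratic form $\hat v(\Phi)=(\Phi^\flat)^2-(\Phi^2)^\flat$ is unchanged by adding a constant to $\Phi$. By (A.3) and Lemma A.1(c),
$$\mathbb E|\hat v(\Psi)-\hat v(\Psi_1)|=o(1/N).$$

Write $\Psi_1^\flat=\sum_It_I$, where $t_{\{i\}}=a_i/N$ and $t_{\{i,j\}}=k_{ij}/(N)_2$. By (A.2),
$$(\Psi_1^2)^\flat=\sum_{I\cap I'=\emptyset}\frac{(N)_{|I|}(N)_{|I'|}}{(N)_{|I|+|I'|}}\,t_It_{I'} .$$
The coefficients are $1+O(1/N)$. For each pair of sizes $(|I|,|I'|)$, the corresponding sum is $O_p(1/N)$ by (A.3). Therefore
$$N\hat v(\Psi_1)=\frac1N\sum_ia_i^2+\frac{N}{(N)_2^2}\sum_{i<j}k_{ij}^2+\frac2{(N)_2}\sum_{i\ne j}a_ik_{ij}+\frac{N}{(N)_2^2}\sum_{i,j,l\ \rm distinct}k_{ij}k_{il}+O_p(1/N).$$

The first two terms have total mean $s_n^2$ and variance $O(1/N)$, by (A.4). The last two sums have mean zero.

In the second moment of the third sum, a nonzero term is of one of two types. It may have a common $j$ and distinct $i,i'$, giving $O(N^3)$ terms of size $O(1)$. Otherwise it uses only two indices, giving $O(N^2)$ terms of size $O(N)$.

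In the second moment of the fourth sum, there are again two types. A common pair $\{j,l\}$ with distinct $i,i'$ gives $O(N^4)$ terms equal to $\operatorname{tr}(Q\Sigma_\zeta)^4=O(N)$. The remaining nonzero terms use three indices, giving $O(N^3)$ terms of size $O(N^2)$.

After normalization, both sums have second moment $O(1/N)$. Thus $N\hat v-s_n^2\to0$ in probability. ∎

### A.4 Proof of Theorem 3.2(ii)

We use the second-moment method, as in [8]. Take standard Gaussian covariates. Under $P_\emptyset$, let $A\sim\mathrm{Bernoulli}(1/2)$ and $y\sim N(0,1)$ be independent of each other and of $x$. Then $\Delta=0$. If $p\le n$, compare this law with a shift of the treated intercept by $\varepsilon/\sqrt n$, for a small constant $\varepsilon$. Le Cam's two-point bound gives the result.

If $p>n$, put $\alpha^2=\varepsilon\sqrt p/n$. For a unit vector $u$, let $X=u^\top(x_1,\dots,x_p)$, and define $P_u$ as follows. The propensity score is $\sigma(\alpha X)$. Let $\mu_\alpha$ and $v_\alpha$ be the mean and variance of $X$ given $A=1$. In the control arm, $y\sim N(0,1)$. In the treated arm,
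$$y\mid x\sim N\big(\alpha(X-\mu_\alpha),\ 1-\alpha^2v_\alpha\big).$$
Then $|\Delta|=\alpha\mu_\alpha=2\alpha^2\,\mathbb E\sigma'(\alpha X)\ge c\alpha^2$.

Expand $dP_u/dP_\emptyset$ in orthonormal Hermite polynomials of $X$. Let $c_j$ be the squared $L^2$ norm of the $j$th coefficient, which is a function of $(A,y)$. Direct Gaussian integration gives $\sum_jc_j=1+O(\alpha^2)$. By symmetry, $P_u(A=1)=1/2$, so $c_0-1$ is half the $\chi^2$ divergence of the law of $y$ given $A=1$ from $N(0,1)$.

The generating function of the Hermite moments of that law is
$$\mathbb E[e^{ty-t^2/2}\mid A=1]=e^{-\alpha^2t^2v_\alpha/2}\,\mathbb E[e^{\alpha t(X-\mu_\alpha)}\mid A=1].$$
Its coefficients of $t$ and $t^2$ vanish. Its coefficient of $t^j$ is at most $(C\alpha)^j/\sqrt{j!}$ in absolute value. Hence $0\le c_0-1\le C\alpha^6$.

Mix $P_u^n$ over $u$ uniform on $\{\pm p^{-1/2}\}^p$. For an independent copy $u'$, the divergence of the mixture from $P_\emptyset^n$ satisfies
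$$1+\chi^2=\mathbb E\Big(\sum_jc_j(u^\top u')^j\Big)^n\le e^{Cn\alpha^6}\,\mathbb Ee^{C\varepsilon\sqrt p\,|u^\top u'|}\le1+C\varepsilon+o(1).$$
Here $n\alpha^6\to0$ because $p\le n^{4/3-\delta}$. For small $\varepsilon$, the total variation distance is at most $1/2$, and Le Cam's bound applies. ∎

## Appendix B. Proof of Lemma A.1

Let $\mathcal B=\{\Theta:\|\Theta\|\le8K\}$. We need five lemmas. The first four are proved in Appendix D, and the last in Appendix C.

**Lemma B.1 (Polynomial links).** *Let $\Omega(t)=\exp(\|t\|^2/4\varsigma^2)$. Then $\mathbb E^\otimes\Omega(\Theta^\top x)^{16}\le2$ on $\mathcal B$. For all $r$, we have $\|\nabla^rh_D\|\le C(CD)^{r/2}\Omega$. For $r\le4$, we have $\|\nabla^r(h_D-h)\|\le Cn^{-3}\Omega$ and $\|\nabla^rh_D\|\le C\Omega$. The same bounds hold for $f_D$.*

**Lemma B.2 (Monotonicity).** *On $\mathcal B$, the first three derivatives of $M,F,R_{z_0},F_{z_0}$ have operator norm at most $C$. There is a constant $\mu>0$ such that, for $R=M$ or $R=R_{z_0}$,*
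$$\langle U,\nabla R(\Theta)[U]\rangle\ge\mu\|U\|^2.$$

Fix $\eta>0$ small enough that $\|I-\eta H\|_{\rm op}\le q<1$, for a constant $q$, whenever $H$ satisfies these bounds up to a factor of two.

**Lemma B.3 (Bias).** *On an event $\mathcal E$ as in Lemma A.1, $R_{z_0}$ has a unique zero $\Theta^*$ in $\mathcal B$. It satisfies $\|\Theta^*-\bar\Theta\|=o(1)$ and $|F_{z_0}(\Theta^*)-\Delta|\le Cn^{-\delta/2}r_n$.*

**Lemma B.4 (Newton's method).** *The degree of $\Psi$ is $n^{o(1)}$, and $\|\,\|Z_1\|\,\|_2\le e^{CL^3}$. On $\mathcal E$, the iterates at $z_0$ satisfy $\Theta_t\in\mathcal B$ and $\|W_j\|\le C$. For $z$ near $z_0$, the map $R_z$ has a unique zero $\Theta(z)$ in $\mathcal B$. With $\psi(z)=F_z(\Theta(z))$,*
$$\|\nabla^j\Psi(z_0)-\nabla^j\psi(z_0)\|_{\rm op}\le e^{-L^6}\qquad(j=0,1,2).$$

**Lemma B.5 (All-orders variance bound).** *Let $A_r=\mathbb E(\nabla^r\Psi(z_0)[\xi_1,\dots,\xi_r])^2$ and $\mathcal V(t)=\sum_{r\ge1}A_rt^r/r!$. On $\mathcal E$, there is $t_n=n^{-1+\delta/4-o(1)}$ such that*
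$$\mathcal V(t_n)\le\bar p\,n^{-2+\delta/2+o(1)}.$$

*Proof of Lemma A.1.* Part (b) follows from Lemmas B.3 and B.4.

**Orders three and higher.** Since $\Psi$ has degree $n^{o(1)}$, we have $(N')_r\ge(N/4)^r$ for every order that occurs. The terms of order at least three in (A.2) have total variance
$$\sum_{r\ge3}\frac{A_r}{r!\,(N')_r}\le\Big(\frac4{Nt_n}\Big)^3\mathcal V(t_n)\le n^{-\delta/4+o(1)}r_n^2.\tag{B.1}$$

**Orders one and two.** By Lemma B.4, replacing the first two derivatives of $\Psi$ by those of $\psi$ causes an $L^2$ error smaller than any power of $n$. To compute the latter, put
$$H=\nabla R_{z_0}(\Theta^*),\qquad\Lambda=H^{-\top}\nabla F_{z_0}(\Theta^*),\qquad\mathcal L(\Theta,z)=F_z(\Theta)-\langle\Lambda,R_z(\Theta)\rangle .$$
Then $\|\Lambda\|\le C$, $\psi(z)=\mathcal L(\Theta(z),z)$ and $\partial_\Theta\mathcal L(\Theta^*,z_0)=0$. At $(\Theta^*,z_0)$, define
$$a(\xi)=\partial_z\mathcal L[\xi],\qquad u(\xi)=\partial_z\partial_\Theta\mathcal L[\xi],\qquad w(\xi)=-H^{-1}\partial_zR[\xi].$$
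The chain rule gives $\nabla\psi[\xi]=a(\xi)$ and
$$\nabla^2\psi[\xi,\xi']=\langle u(\xi),w(\xi')\rangle+\langle u(\xi'),w(\xi)\rangle+\partial_\Theta^2\mathcal L[w(\xi),w(\xi')]+\partial_z^2\mathcal L[\xi,\xi'].\tag{B.2}$$
Take $\zeta=(a,u,w)$, and let $k$ be the sum of the first three terms. The corresponding matrix $Q$ has bounded operator norm.

For a polynomial $\chi$, let $\chi_{\mathcal S}$ denote its Hoeffding components under $P^\otimes$, indexed by sets $\mathcal S$ of blocks. Since $E_z$ is a product over blocks,
$$\partial_zE_z\chi[\xi_1]=\sum_B\chi_{\{B\}}(x_B),\qquad\partial_z^2E_z\chi[\xi_1,\xi_2]=\sum_{B\ne B'}\chi_{\{B,B'\}}(x_B,x'_{B'}).$$
Here $x,x'$ are the independent $P^\otimes$ draws underlying $Z_1,Z_2$. By orthogonality, the second expression has second moment at most $2\operatorname{Var}\chi$. Thus the last term in (B.2) contributes variance $O(n^{-2})$ to the polar form. Together with (B.1), this proves (c).

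**Fourth moments.** The map $\chi\mapsto(\chi_{\{B\}})_B$ has norm at most $1$ from $L^2$ to $\ell^2(L^2)$, and at most $2$ from $L^\infty$ to $\ell^\infty(L^\infty)$. Riesz–Thorin interpolation gives $\sum_B\|\chi_{\{B\}}\|_4^4\le4\|\chi\|_4^4$. By independence,
$$\Big\|\sum_B\chi_{\{B\}}\Big\|_4^4\le3\|\chi\|_2^4+4\|\chi\|_4^4 .$$
This is a special case of Bourgain's bound for Hoeffding projections.

Each unit projection of $\zeta$ is a bounded linear functional of $V-\mathbb EV$ plus such a sum, with $\|\chi\|_4\le C$ by Lemma B.1. Conditions (A2) and (A4) bound the fourth moment of the part involving $V$.

**Nondegeneracy.** Let $\Lambda_2$ be the second column of $\Lambda$. The second column of the equation $H^\top\Lambda=\nabla F_{z_0}$ is
$$\omega\,\mathbb E^\otimes[\sigma_D(t_1)g_D'(t_2)xx^\top]\Lambda_2=\mathbb E^\otimes[x\,g_D'(t_2)],\qquad t=\Theta^{*\top}x,$$
where $\sigma_D,g_D$ are the truncated links. The constant coordinate on the right is at least $c$. Hence $\|\Lambda_2\|\ge c$. Since $V$ is independent of the block features,
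$$\mathbb Ea_1^2\ge\operatorname{Var}\langle\Lambda,V\rangle\ge\omega^2\,\mathbb E\big[(\Lambda_2^\top x)^2\sigma(x^\top\beta)v_0(x^\top\beta^{(1)})\big]\ge c.$$
The last step uses (D.1) below. ∎

## Appendix C. Proof of Lemma B.5

Fix an integer $n_0\in[n^{1-\delta/4},n]$ and put $\rho=1/n_0$. By (A.1),
$$\rho b\le1,\qquad\rho G\le1,\qquad\rho\le\rho^2\bar p,\qquad\sqrt b\,\rho\sqrt{\bar p}\le2n^{-\delta/4}.\tag{C.1}$$
A *batch* is an average $\bar z$ of $n_0$ fresh copies of $Z$. Write $\bar m$ for its $V$-component. The functional $E_{\bar z}$ integrates against $\hat P$, the product of the independent empirical measures of the blocks.

### C.1 A split estimator

Set $\hat\Theta_0=0$, and start each inner loop with $\hat W_0=0$. Given $\hat W_j$, take $D$ fresh independent copies $\hat\Theta^{(1)},\dots,\hat\Theta^{(D)}$ of $\hat\Theta_t$, and one fresh batch. Define
$$\hat\chi(x)=h_D^\flat\big((\hat\Theta^{(l)\top}x)_{l\le D}\big)+(\nabla h_D)^\flat\big((\hat\Theta^{(l)\top}x)_{l\le D}\big)[\hat W_j^\top x],$$
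$$\hat W_{j+1}=\hat W_j-\eta\big\{E_{\bar z}[x\hat\chi(x)^\top]-\bar m\big\}.\tag{C.2}$$
These polar forms have $D$ arguments. Let $\hat\Theta_{t+1}$ be $\hat W_{J_t}$ plus a further fresh copy of $\hat\Theta_t$. Finally, with fresh copies of $\hat\Theta_T$ and a fresh batch, set
$$\hat F=E_{\bar z}f_D^\flat\big((\hat\Theta^{(l)\top}x)_{l\le D}\big).$$

The construction uses $n_b\le(CJD)^{T+1}=n^{o(1)}$ batches. Each batch consists of independent pieces, namely $\bar m$ and one vector for each block. Every output is affine in each piece. If all batches equal $z$, the construction reduces to (2.2), and $\hat F=\Psi(z)$. In particular, all random iterates are unbiased for the deterministic iterates at $z_0$.

### C.2 One step

**Lemma C.1.** *In (C.2), let $S_0=\operatorname{Cov}(\hat W_j)$ and $S_1=\operatorname{Cov}(\hat\Theta_t)$. Put*
$$\varphi=\max(\|S_0\|,\|S_1\|,\rho\sqrt{\bar p}),\qquad\lambda=D^{12}.$$
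*If $\lambda\sqrt b\,\varphi\le1$, then*
$$\|\operatorname{Cov}\hat W_{j+1}\|\le\|S_0\|+\lambda\big(\|S_1\|+\rho\sqrt{\bar p}+\sqrt b\,\varphi^2\big),$$
$$\|\operatorname{Cov}\hat W_{j+1}\|_{\rm op}\le\|S_0\|_{\rm op}+\lambda\big(\|S_1\|_{\rm op}+\varphi^2\big).$$
*With $S_1=\operatorname{Cov}\hat\Theta_T$ and $S_0=0$, the same condition gives $\operatorname{Var}\hat F\le\lambda(\|S_1\|_{\rm op}+\varphi^2)$.*

*Proof.* Let $\epsilon_0$ be the centered version of $\hat W_j$, and $\epsilon_l$ that of $\hat\Theta^{(l)}$. Formula (A.2) gives
$$\hat\chi(x)=\sum_{I\subset\{0,\dots,D\}}c_I(x)\big[(\epsilon_l^\top x)_{l\in I}\big].$$
The deterministic tensors $c_I(x)$ involve derivatives of $h_D$ of order at most $|I|+1$, and at most one factor $W_j^\top x$. Lemmas B.1 and B.4 give $\|c_\emptyset\|_8\le C$, and $\|c_I\|_8\le(CD)^{|I|}$ for nonempty $I$.

Let $Y_I$ be the contribution of $I$ to $E_{\bar z}[x\hat\chi(x)^\top]$. For singletons, write $Y_I=\bar Y_I+\tilde Y_I$, where $\bar Y_I$ is the conditional expectation given the $\epsilon_l$. All these terms, and $\bar m$, are mutually uncorrelated.

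**Linear terms.** We have $\epsilon_0-\eta\bar Y_{\{0\}}=(I-\eta\nabla R_{z_0}(\Theta_t))\epsilon_0$, and this linear map is a contraction. For $l\ge1$, the term $\bar Y_{\{l\}}$ is a linear map of $\epsilon_l$ with operator norm at most $CD$.

For any $\chi$, we have
$$\operatorname{Var}\Big(\int\chi\,d\hat P\Big)=\sum_{\mathcal S\ne\emptyset}\rho^{|\mathcal S|}\,\mathbb E\chi_{\mathcal S}^2\le\rho\operatorname{Var}\chi.$$
Thus the covariances of $Y_\emptyset$ and $\bar m$ have operator norm at most $C\rho\le C\varphi^2$, and Frobenius norm at most $C\rho\sqrt{\bar p}$.

It remains to bound the total covariance $S_{\rm rem}$ of the $\tilde Y_I$ and of the $Y_I$ with $|I|\ge2$. We will show that
$$\|S_{\rm rem}\|_{\rm op}\le(CD)^{10}\varphi^2,\qquad\operatorname{tr}S_{\rm rem}\le(CD)^{10}b\,\varphi^2.\tag{C.3}$$
The bound $\|S_{\rm rem}\|^2\le\|S_{\rm rem}\|_{\rm op}\operatorname{tr}S_{\rm rem}$ then completes the proof.

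**Two draws from $\hat P$.** Two conditionally independent draws $x,x'$ from $\hat P$ have the following joint law. Choose a random set $\mathcal S$ by including each block independently with probability $\rho$. Draw $x$ from $P^\otimes$. Copy $x$ to $x'$ on $\mathcal S$, and draw the other blocks of $x'$ independently.

Let $\Gamma_l(x,x')=\mathbb E_\epsilon[\epsilon_l^\top x\,x'^\top\epsilon_l]$, a $3\times3$ matrix. For $\|U\|=1$, independence of the $\epsilon_l$ gives $\mathbb E\langle U,Y_I\rangle^2=\mathbb E\,\mathcal K(x,x')$, where
$$|\mathcal K(x,x')|\le\|U^\top x\|\,\|U^\top x'\|\,\|c_I(x)\|\,\|c_I(x')\|\prod_{l\in I}\|\Gamma_l(x,x')\|.\tag{C.4}$$
Summing over an orthonormal basis of matrices $U$ gives the corresponding formula for the trace. Its kernel obeys (C.4) with $|x^\top x'|$ in place of the first two factors.

Put
$$t_B=\mathbb E\|(\epsilon_0)_B\|^2+\mathbb E\|(\epsilon_1)_B\|^2,\qquad t_{\mathcal S}=\sum_{B\in\mathcal S}t_B,$$
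where the subscript $B$ selects rows. Comparing traces with Frobenius norms yields
$$\sum_Bt_B\le C\sqrt{\bar p}\,\varphi,\qquad\sum_Bt_B^2\le Cb\,\varphi^2.\tag{C.5}$$

For independent sub-Gaussian vectors $X,X'$ and a deterministic matrix $S$, conditioning and Minkowski's inequality give
$$\|X^\top SX'\|_q\le C\sqrt q\,\big\|\,\|SX'\|\,\big\|_q\le Cq\|S\|\qquad(q\ge2).$$
Split $x$ and $x'$ into shared and unshared coordinates. This inequality controls three of the four resulting terms in $\Gamma_l$. The fourth is at most $C\,\mathbb E_\epsilon\|\epsilon_l^\top x_{\mathcal S}\|^2$, whose $L^q$ norm is at most $Cq\,t_{\mathcal S}$ by Minkowski's inequality. Conditionally on $\mathcal S$, it follows that
$$\|\Gamma_l\|_q\le Cq(\varphi+t_{\mathcal S}),\qquad\|x^\top x'\|_4\le Cb(1+|\mathcal S|).$$
The second bound uses the same splitting and $\sqrt{\bar p}\le b$.

Let $r=|I|\ge1$. Apply Hölder's inequality to (C.4), with each $\Gamma_l$ in $L^{2r}$. This gives
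$$\mathbb E(|\mathcal K|\mid\mathcal S)\le(CD)^{3r}(\varphi+t_{\mathcal S})^r.\tag{C.6}$$
The trace kernel satisfies the same bound multiplied by $b(1+|\mathcal S|)$.

**Terms with $r\ge2$.** We have $t_{\mathcal S}^r\le|\mathcal S|^{r-1}\sum_{B\in\mathcal S}t_B^r$. Given $B\in\mathcal S$, the variable $|\mathcal S|-1$ is binomial with mean at most one. Hence, by (C.1) and (C.5),
$$\mathbb E\big[(1+|\mathcal S|)(\varphi+t_{\mathcal S})^r\big]\le(Cr)^r\Big(\varphi^r+\rho\sum_Bt_B^r\Big)\le(Cr)^r\varphi^2(\sqrt b\,\varphi)^{r-2}.$$
There are at most $(D+1)^r$ sets of size $r$, and $r\le D+1$. Their total contribution to the operator norm is at most
$$\sum_{r\ge2}(CD)^{5r}\varphi^2(\sqrt b\,\varphi)^{r-2}\le(CD)^{10}\varphi^2.$$
Their contribution to the trace is at most $b$ times this bound.

**Terms with $r=1$.** Since $\mathbb E(\mathcal K\mid\mathcal S=\emptyset)=\mathbb E\langle U,\bar Y_I\rangle^2\ge0$,
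$$\mathbb E\langle U,\tilde Y_I\rangle^2=\mathbb E\mathcal K-\mathbb E(\mathcal K\mid\mathcal S=\emptyset)\le\mathbb E[\mathcal K\mathbf 1_{\mathcal S\ne\emptyset}].$$
The same holds for the trace. Now use (C.6) and
$$\mathbb E\big[(1+|\mathcal S|)(\varphi+t_{\mathcal S})\mathbf 1_{\mathcal S\ne\emptyset}\big]\le C\rho\Big(G\varphi+\sum_Bt_B\Big)\le C\rho\sqrt{\bar p}\,\varphi\le C\varphi^2 .$$
This proves (C.3). The bound for $\hat F$ follows from the same argument, with the leading factor $x$ omitted. ∎

### C.3 Iterating the bound

Let $\varphi_t=\max(\|\operatorname{Cov}\hat\Theta_t\|,\rho\sqrt{\bar p})$. We claim that $\varphi_t\le(4J\lambda)^t\rho\sqrt{\bar p}$.

Since $(4J\lambda)^T=n^{o(1)}$, the induction hypothesis and (C.1) give $9J^2\lambda^2\sqrt b\,\varphi_t\le1$. Lemma C.1 therefore applies throughout the inner loop and gives, by induction on $j$,
$$\|\operatorname{Cov}\hat W_j\|\le3j\lambda\varphi_t.$$
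Thus $\varphi_{t+1}\le4J\lambda\varphi_t$, proving the claim.

Every value of $\varphi$ in the construction is consequently at most $n^{o(1)}\rho\sqrt{\bar p}$. The operator norm recursion in Lemma C.1 now yields
$$\operatorname{Var}\hat F\le n^{o(1)}\rho^2\bar p.\tag{C.7}$$

### C.4 Passing to derivatives of $\Psi$

We use the complex Gaussian representation of the Bargmann–Fock norm. Because $\hat F$ is affine in each independent piece, its variance depends only on the covariances of the pieces. Replace the centered batches by independent circular complex Gaussian vectors $\gamma_1,\dots,\gamma_{n_b}$ with $\mathbb E\gamma_i\gamma_i^*=\rho\operatorname{Cov}(Z)$. This leaves $\mathbb E|\hat F-\Psi(z_0)|^2$ unchanged.

The deviations $\gamma_i-\bar\gamma$ are independent of their average $\bar\gamma$. Their joint law is invariant under multiplication by $e^{\mathrm i\theta}$, so every homogeneous polynomial of positive degree in them has mean zero. Therefore $\mathbb E(\hat F\mid\bar\gamma)=\Psi(z_0+\bar\gamma)$. Jensen's inequality and Wick's formula give
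$$\operatorname{Var}\hat F\ge\mathbb E|\Psi(z_0+\bar\gamma)-\Psi(z_0)|^2=\mathcal V(\rho/n_b).$$
Take $n_0=\lceil n^{1-\delta/4}\rceil$ and $t_n=\rho/n_b$. Then (C.7) proves Lemma B.5. ∎

## Appendix D. Proofs of Intermediate Results

### D.1 Proof of Lemma B.1

Choose $\varsigma\ge1$ large enough that sub-Gaussianity gives the stated moment bound. For $\phi\in\{\sigma,g\}$, write $\phi(t)=\sum_jc_jH_j(t/\varsigma)$, where the $H_j$ are the orthonormal Hermite polynomials. With $X\sim N(0,1)$,
$$\sum_j(j)_rc_j^2=\varsigma^{2r}\,\mathbb E\phi^{(r)}(\varsigma X)^2\le C^{2r+2}(r!)^2 .$$
For $1\le r\le j/2$, this implies $c_j^2\le C^2(2C^2r^2/j)^r$. Taking $r=\lfloor\sqrt j/3C\rfloor$ gives the classical decay $|c_j|\le Ce^{-c\sqrt j}$.

Now use $H_j'=\sqrt jH_{j-1}$ and Cramér's inequality $|H_j(t)|\le2e^{t^2/4}$. The $r$th derivative of the truncation is at most $CD^{r/2}e^{t^2/4\varsigma^2}$. For $C_0$ large, the tail and its first four derivatives are at most $n^{-3}e^{t^2/4\varsigma^2}$. Taking products proves the lemma. ∎

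### D.2 Proof of Lemma B.2

The derivative bounds follow from Hölder's inequality and Lemma B.1. Under either covariate law, (A2) gives $\mathbb E(u^\top x)^2\ge c\|u\|^2$. For $\Theta\in\mathcal B$, the event $\|\Theta^\top x\|>C'$ contributes at most half of this lower bound when $C'$ is large. Thus, for every fixed positive continuous $\chi$,
$$\mathbb E[(u^\top x)^2\chi(\Theta^\top x)]\ge c_\chi\|u\|^2.\tag{D.1}$$

The Jacobian of $h$ is triangular with positive diagonal. For $U=(u_1,u_2,u_3)$, it follows that
$$\langle U,\nabla M[U]\rangle\ge c\|u_1\|^2+c\,\omega(\|u_2\|^2+\|u_3\|^2)-C\omega\|u_1\|(\|u_2\|+\|u_3\|),$$
where $c,C$ do not depend on $\omega$. Choose $\omega$ small. The same argument applies under $P^\otimes$, and replacing $h$ by $h_D$ changes the derivative by $O(n^{-3})$. ∎

### D.3 Proof of Lemma B.3

Let $\mathcal G_1$ and $\mathcal G_2$ contain the nonconstant coordinates within $\ell$ and $2\ell$ positions of a cut, respectively. Each coordinate belongs to $\mathcal G_2$ with probability at most $4\ell/b$.

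**A cutting inequality.** Suppose that $W$ has bounded norm and a bounded number of columns. Suppose also that $\Phi$ and its first two derivatives are bounded by $Ce^{C\|t\|}$. We claim that
$$|\mathbb E\Phi(W^\top x)-\mathbb E^\otimes\Phi(W^\top x)|\le C\|W_{\mathcal G_2}\|^2+Cn^{-2}.\tag{D.2}$$

Write $W^\top x=X_0+X_1+X_2$, using the coordinates in $\mathcal G_2^c$, $\mathcal G_2\setminus\mathcal G_1$ and $\mathcal G_1$, respectively. Taylor's theorem gives
$$\Phi(W^\top x)=\Phi(X_0+X_1)+\nabla\Phi(X_0)^\top X_2+\mathrm{Rem}.$$
Under either law, $\mathbb E|\mathrm{Rem}|\le C\|W_{\mathcal G_2}\|^2$.

The first term depends on intervals in distinct blocks, separated by $2\ell$ indices. Their joint laws under the two measures differ by at most $Gn^{-6}$ in total variation.

For the second term, under either measure, the intervals forming $X_0$ and the vector $X_2$ are within total variation $CGn^{-6}$ of mutually independent. The marginals of those intervals agree under the two measures, and so does the mean of $X_2$. Thus the expectations agree once independence is imposed.

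By Cauchy–Schwarz, these total variation errors change expectations by at most $C(Gn^{-6})^{1/2}\le Cn^{-2}$. This proves (D.2).

**The effect on the ATE.** Define
$$\bar\Lambda=\nabla M(\bar\Theta)^{-\top}\nabla F(\bar\Theta),\qquad\bar{\mathcal L}(\Theta)=F(\Theta)-\langle\bar\Lambda,M(\Theta)-\mathbb EV\rangle.$$
Then $\bar{\mathcal L}(\bar\Theta)=\Delta$ and $\nabla\bar{\mathcal L}(\bar\Theta)=0$. The bounded matrices $\bar\Theta,\bar\Lambda$ do not depend on the offset. Hence
$$e^2:=\|\bar\Theta_{\mathcal G_2}\|^2+\|\bar\Lambda_{\mathcal G_2}\|^2$$
has mean at most $C\ell/b$. Let $\mathcal E=\{e^2\le n^{-\delta/2}r_n\}$. By (A.1), $\mathbb P(\mathcal E^c)\le Cn^{-\delta/2}$.

Put $\varepsilon=e+n^{-1}$ and $\tilde{\mathcal L}=F_{z_0}-\langle\bar\Lambda,R_{z_0}\rangle$. Apply (D.2) with $W=(\bar\Theta,\bar\Lambda,\varepsilon U)$, where $\|U\|=1$. Use it for the integrands of $\bar{\mathcal L}$, of $\langle\varepsilon U,M\rangle$, and of $\langle\varepsilon U,\nabla\bar{\mathcal L}\rangle$. Each error is $O(\varepsilon^2)$. Dividing the last two by $\varepsilon$ and using Lemma B.1 gives
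$$|\tilde{\mathcal L}(\bar\Theta)-\Delta|\le C\varepsilon^2,\qquad\|R_{z_0}(\bar\Theta)\|+\|\nabla\tilde{\mathcal L}(\bar\Theta)\|\le C\varepsilon .$$

The map $\Theta\mapsto\Theta-\eta R_{z_0}(\Theta)$ is a contraction on $\mathcal B$. On $\mathcal E$, it maps a ball of radius $C\varepsilon$ around $\bar\Theta$ into itself. It therefore has a unique fixed point $\Theta^*$, with $\|\Theta^*-\bar\Theta\|\le C\varepsilon$. Taylor's theorem now gives
$$F_{z_0}(\Theta^*)=\tilde{\mathcal L}(\Theta^*)=\Delta+O(\varepsilon^2).\qquad∎$$

### D.4 Proof of Lemma B.4

If $d_t$ is the degree of $\Theta_t$ in $z$, then (2.2) gives $d_{t+1}+1\le CJD(d_t+1)$. Since $T=O(\log L)$, the degree $d$ of $\Psi$ is at most $\exp(C(\log L)^2)=n^{o(1)}$.

The feature dimension is at most $e^{CL^3}$. So are the $L^2$ norm of $\|Z_1\|$ and the sums of the absolute coefficients of $R_z(\Theta)$ and $F_z(\Theta)$. These polynomials have degree $O(L^2)$ in $(\Theta,z)$. Their derivatives of order at most four are therefore bounded by $e^{CL^5}$ on $\mathcal B\times\{\|z-z_0\|\le1\}$.

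For $\|z-z_0\|\le e^{-L^6}$, the bounds of Lemma B.2 consequently persist up to a factor of two. The contraction argument gives a unique zero $\Theta(z)$, with $\|\Theta(z)\|\le3K$. Implicit differentiation bounds the third derivative of $\psi$ by $e^{CL^5}$ on this neighborhood.

Let $e_t=\|\Theta_t-\Theta(z)\|$. The first $T_0$ steps satisfy $e_{t+1}\le qe_t$. In subsequent steps, with $H=\nabla R_z(\Theta_t)$,
$$W_j=-\{I-(I-\eta H)^j\}H^{-1}R_z(\Theta_t).$$
Thus $\|W_j\|\le C$ and $e_{t+1}\le C_1e_t^2+C_1q^Je_t$. Choose the constant $T_0$ so that $C_1e_{T_0}\le1/4$. The errors then decrease, all iterates stay in $\mathcal B$, and
$$e_T\le C\max\big(2^{-2^{T-T_0}},q^J\big)\le Ce^{-cL^8}.$$
Hence $|\Psi-\psi|\le Ce^{-cL^8}$ on the neighborhood.

Finally, restrict to any line segment centered at $z_0$ with half-length $\tau=e^{-L^7}$. On this segment, $\Psi$ minus the quadratic Taylor polynomial of $\psi$ is a polynomial of degree at most $d+2$, bounded by $e^{CL^5}\tau^3$. Markov's inequality for polynomials bounds its $j$th derivative at the center by
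$$\big((d+2)^2/\tau\big)^je^{CL^5}\tau^3\le e^{-L^6}\qquad(j\le2).$$
Taking the supremum over directions proves the lemma. ∎
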